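\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\LL{\mathcal{L}}
\def\cA{\mathcal{A}}
\def\FF{\mathcal{F}}
\def\pa{\partial}
\def\bp{\bar\partial}
\def\ve{\varepsilon}
\def\SLE{\mathrm{SLE}}
\def\CLE{\mathrm{CLE}}
\def\LF{\mathrm{LF}}
\def\QD{\mathrm{QD}}
\def\GQD{\mathrm{GQD}}
\DeclareMathOperator{\cp}{cap}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\renewcommand\themthm{\Alph{mthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem*{eg*}{Example}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Ward's identities and screening for SLE loops]{Ward's identities and screening for SLE loops: \\ Cardy's area formula and universal amplitudes}
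\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cardy predicted in 1994 that the mean area of a long self-avoiding loop is $4\pi/5$ times its mean square radius of gyration. We prove this for the $\SLE(8/3)$ loop of fixed natural length. For the $\SLE(\kappa)$ loop with $\kappa\in(0,8)$, $\kappa\ne4$, we show that the ratio is $\pi(8+\kappa)/(8+2\kappa)$. A Ward identity replaces the radius of gyration by the logarithmic capacity, and the area is then evaluated as a screening integral. We deduce the universal finite-size correction to the number of CLE loops on a cylinder, which gives the Kleban--Ziff constant at $\kappa=6$. We also prove the Cardy--Saleur amplitude relation for whole-plane SLE.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Besides critical exponents, conformal field theory (CFT) predicts universal amplitudes for planar self-avoiding walks and loops of a given length. Cardy and Saleur \cite{CS}, with a correction by Caracciolo, Pelissetto and Sokal \cite{CPS}, predicted that a long self-avoiding walk satisfies
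\begin{equation}\label{CSintro}
\tfrac{246}{91}\,\E R^2-2\,\E R_m^2+\tfrac12\,\E R_e^2=0
\end{equation}
to leading order. Here $R$ is the radius of gyration, $R_m$ is the root mean square distance of a monomer from the endpoints, and $R_e$ is the end-to-end distance. For a long self-avoiding loop enclosing the area $A$, Cardy \cite{C94} predicted that
\begin{equation}\label{Cintro}
\E A\,/\,\E R^2=4\pi/5,
\end{equation}
and he extended the argument to Ising and percolation cluster boundaries in \cite{C94b}. These derivations use sum rules related to the $c$-theorem \cite{C88} in a massive field theory. Another prediction that involves the central charge, due to Kleban and Ziff \cite{KZ}, is that the number of critical percolation clusters on a cylinder has a finite-size correction with coefficient $5\sqrt3/24$.

Schramm--Loewner evolution (SLE) gives these statements a meaning in the continuum. Werner \cite{W} constructed the conformally invariant measure on self-avoiding loops, and Zhan \cite{Z} constructed the $\SLE(\kappa)$ loop measure for all $\kappa\in(0,8)$. The role of the length is played by the Minkowski content \cite{LR}.

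Several exact results on these loops are known. Garban and Trujillo Ferreras \cite{GT} proved that a filled Brownian loop of unit duration has mean area $\pi/5$. Schramm, Sheffield and Wilson \cite{SSW} found the law of the conformal radii in the conformal loop ensemble (CLE). Ang, Cai, Sun and Wu \cite{ACSW} computed the law of the electrical thickness of an SLE loop from the welding theorem of Ang, Holden and Sun \cite{AHS2}. See \cite{JSW,MW} for recent formulas in the disc and the annulus. These results do not fix the natural length of the loop, and they do not involve its radius of gyration. To our knowledge, neither \eqref{CSintro} nor \eqref{Cintro} has been proved for SLE.

In this paper we prove the continuum forms of all three predictions. Ward's identities and screening also appear in the work of Byun, Kang and Tak \cite{BKT} on annulus SLE, which builds on \cite{KM,DF}. They express Ward's equations through Lie derivatives and a derivative in the modulus. They then obtain exact formulas by \emph{screening}: the charges of a free field are arranged to be neutral, and a vertex field of conformal dimension one is integrated over its position. Our argument has two main steps.

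First, the Lie derivative along $z^2\pa_z$ gives a Ward identity for the loop measure. It expresses the mean square radius of gyration through the logarithmic capacity, and so removes the natural length from the problem. Infinitesimal invariance of loop measures was used earlier, for other ends, by Chavez and Pickrell \cite{CP} and by Baverez and Jego \cite{BJ}.

Second, we regard the enclosed area as a screening integral for an auxiliary Liouville field. We move the background charge of this field onto an equipotential curve of the loop. Inside that curve the field is free, and the screening field $e^{\gamma\phi}$ has constant mean. The same integral can be evaluated from the exterior of the loop by conformal welding \cite{AHS2} and the exact laws in \cite{ARS,Remy}. Among earlier works, \cite{ACSW} is closest to this step.

\section{Main results}

\subsection{Notation}
Throughout, $\kappa\in(0,8)$ and $d=1+\kappa/8$. For a bounded curve $\eta$ we denote by $m=m_\eta$ its $d$-dimensional Minkowski content measure. Its length, center of mass and radius of gyration are given by
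$$
L=\int dm,\qquad c=\frac1L\int z\,dm(z),\qquad R^2=\frac1L\int|z-c|^2\,dm(z).
$$
The capacity $\cp>0$ and the conformal center $b$ are defined by the expansion $w\mapsto \cp\cdot w+b+O(1/w)$ of the conformal map from $\{|w|>1\}$ onto the unbounded component of $\C\setminus\eta$.

For a loop $\eta$, let $U$ be the set of points with nonzero winding number, and let $\widehat U$ be the union of all bounded components of $\C\setminus\eta$. Their areas are $A$ and $\widehat A$. For a simple loop, $U=\widehat U$. The letter $C$ denotes constants in $(0,\infty)$.

\subsection{Basic setup}
Let $\mu=\mu_\kappa$ be the $\SLE(\kappa)$ loop measure, with the orientation forgotten. By \cite[Section 4]{Z} it has the following properties.
\begin{itemize}
\item It is $\sigma$-finite and M\"obius invariant, and $0<L<\infty$ almost everywhere.
\item For a M\"obius map $\varphi$, the measure $m_{\varphi(\eta)}$ is the image of $|\varphi'|^dm_\eta$.
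\item Its two-point function is
\begin{equation}\label{twopt}
\int m_\eta(dz)\,m_\eta(dw)\,\mu(d\eta)=C\,|z-w|^{2d-4}\,d^2z\,d^2w .
\end{equation}
\end{itemize}

By translation and scale invariance, there is a unique measure $\nu$ on loops with $\cp=1$ and $b=0$ such that
\begin{equation}\label{shape}
\int F\,d\mu=\int\nu(d\eta)\int_0^\infty\frac{ds}{s^3}\int_\C F(z+s\eta)\,d^2z .
\end{equation}
The same formula holds with a unique measure $\nu_1$ on loops with $L=1$ and $c=0$.

We call a functional $X$ \emph{quadratic} if $X(z+s\eta)=s^2X(\eta)$. Examples are $A$, $R^2$, $\cp^2$ and $L^{2/d}$. A change of variables in \eqref{shape} shows that $\nu_1$ is the image of $L^{2/d}\nu$ under $\eta\mapsto L^{-1/d}(\eta-c)$. Hence for quadratic $X\ge0$,
\begin{equation}\label{bracket}
\langle X\rangle:=\int X\,d\nu=\int X\,d\nu_1 .
\end{equation}
In particular, the total masses of $\nu$ and $\nu_1$ are $\langle\cp^2\rangle$ and $\langle L^{2/d}\rangle$. When these are finite, we write $\E_{\rm cap}$ and $\E_{\rm len}$ for the normalized expectations. Thus $\E_{\rm len}$ describes loops of fixed length, counted up to translation, as in \eqref{Cintro}.

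\subsection{Statement of main results}
Our first result is Cardy's area formula.

\begin{mthm}\label{ThmA}
Let $\kappa\in(0,8)\setminus\{4\}$. Then $\nu_1$ is finite, $A$ and $R^2$ are integrable, and
$$
\frac{\E_{\rm len}A}{\E_{\rm len}R^2}=\frac{\pi(8+\kappa)}{2(4+\kappa)} .
$$
\end{mthm}

\begin{eg*}
For self-avoiding loops ($\kappa=8/3$) the ratio is $4\pi/5$. For $\kappa=2,\,3,\,16/3,\,6$ it is $5\pi/6$, $11\pi/14$, $5\pi/7$, $7\pi/10$, respectively.
\end{eg*}

For loops of unit capacity, the two expectations can be computed separately.

\begin{mthm}\label{ThmB}
Let $\kappa\in(0,8)\setminus\{4\}$. Then $\nu$ is finite, and
\begin{equation}\label{B1}
\E_{\rm cap}A=\frac{4\pi}{4+\kappa},\qquad \E_{\rm cap}R^2=\frac{8}{8+\kappa}.
\end{equation}
If $\beta=\kappa/4<1$, then for each integer $1\le k<1/\beta$,
\begin{equation}\label{B2}
\E_{\rm cap}\int_{U^k}\prod_{i<j}|z_i-z_j|^{-\kappa}\prod_i d^2z_i
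=\Big(\frac{\pi\,\Gamma(\beta)}{\Gamma(1-\beta)}\Big)^k\,
\frac{\Gamma(1/\beta-k)\,\Gamma(2+\beta-2k\beta)}{\Gamma(1/\beta)\,\Gamma(2+\beta)} .
\end{equation}
\end{mthm}

Next, consider the nested whole-plane $\CLE(\kappa)$. Its loop weight and central charge are
$$
n=-2\cos(4\pi/\kappa),\qquad \mathbf c=13-6(\kappa/4+4/\kappa).
$$
We view $\C\setminus\{0\}$ as a cylinder of circumference $2\pi$, with the metric $|dz|/|z|$. In this metric a loop has length $\int|z|^{-d}dm$. Let $N_\ve(r)$ be the number of loops for which this length exceeds $\ve^d$ and $e^{-r}<\max_{z\in\eta}|z|\le1$.

\begin{mthm}\label{ThmC}
Let $\kappa\in(8/3,8)\setminus\{4\}$. As $\ve\to0$,
$$
\pa_r\,\E N_\ve(r)=\frac{C}{\ve^2}+\frac{n}{12}\frac{d\mathbf c}{dn}+o(1),
\qquad
\frac{n}{12}\frac{d\mathbf c}{dn}=\frac{16-\kappa^2}{32\pi}\cot\frac{4\pi}{\kappa}.
$$
\end{mthm}

In the $O(n)$ model the mean number of loops is $n\,\pa_n\log Z$. Theorem~\ref{ThmC} is therefore the derivative in $n$ of the CFT prediction that the universal part of $\pa_r\log Z$ on a long cylinder is $\mathbf c/12$.

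\begin{eg*}[Percolation]
For $\kappa=6$, the constant term gives $5\sqrt3/12$ loops in a piece of the cylinder whose length equals its circumference. The loops count the clusters of both colors, so this is twice the constant $5\sqrt3/24$ of \cite{KZ}.
\end{eg*}

Finally, let $\eta$ be a whole-plane $\SLE(\kappa)$ from $-1/2$ to $1/2$. For $y>1$ define
$$
\E_yX=\frac{\E\big[L^{-(2y-2)/d}\,X(L^{-1/d}\eta)\big]}{\E\,L^{-(2y-2)/d}} .
$$
By scaling, this is the ensemble of curves of unit length obtained by giving the endpoints $z_1,z_2$ the weight $|z_1-z_2|^{2y-4}$. Set
$$
R_e^2=|z_1-z_2|^2,\qquad R_m^2=\frac1{2L}\int\big(|z-z_1|^2+|z-z_2|^2\big)\,dm(z).
$$

\begin{mthm}\label{ThmD}
For $\kappa\in(0,8)$ and $y>1$, the expectations below are finite, and
$$
\Big(2+\frac dy\Big)\E_yR^2-2\,\E_yR_m^2+\frac12\,\E_yR_e^2=0 .
$$
\end{mthm}

\begin{eg*}[Self-avoiding walk]
Here $d=4/3$ and $y=2-5/48=91/48$. Then $2+d/y=246/91$, which gives \eqref{CSintro}.
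\end{eg*}

\subsection{Organization of the paper and scope}
In Section~\ref{SecLF} we state the results on Liouville fields that we use. Section~\ref{SecScr} evaluates the screening integrals. In Section~\ref{SecWard} we derive Ward's identities and complete the proofs. Appendix~\ref{App} contains a moment bound needed for Theorem~\ref{ThmD}.

All our results concern continuum curves, and we make no claim about the convergence of lattice models. Theorems~\ref{ThmA}--\ref{ThmC} leave out $\kappa=4$ because the welding theorem that we use is subcritical.

\section{Liouville fields and conformal welding}\label{SecLF}

This section collects known results. For $\kappa\ne4$ put
$$
\gamma=\min\big(\sqrt\kappa,\,4/\sqrt\kappa\big),\qquad Q=\frac\gamma2+\frac2\gamma,\qquad \beta=\frac{\gamma^2}{4},\qquad p=\frac{2Q}{\gamma}=1+\frac1\beta .
$$

\subsection{Liouville fields}
For a smooth probability measure $\omega$ on an analytic Jordan curve, write $V^\omega(z)=\int\log|z-w|\,\omega(dw)$. Let $h^\omega$ be the whole-plane Gaussian free field normalized by $(h^\omega,\omega)=0$. Its covariance is
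\begin{equation}\label{cov}
-\log|z-w|+V^\omega(z)+V^\omega(w)-(V^\omega,\omega).
\end{equation}
Let $\omega_0$ be the uniform probability measure on the unit circle. Let $h_\D$ be the Gaussian field in the unit disc $\D$ with covariance $-\log|z-w|-\log|1-z\bar w|$. The Liouville measures are defined as follows:
\begin{itemize}
\item $\LF_\C$ is the law of $h^{\omega_0}-2QV^{\omega_0}+x$, with $x$ sampled from $e^{-2Qx}dx$;
\item $\LF_\D$ is the law of $h_\D+x$, with $x$ sampled from $e^{-Qx}dx$.
\end{itemize}

A conformal map $f$ pulls a field $\phi$ back to $\phi\circ f+Q\log|f'|$. The measure $\LF_\C$ is invariant under this action of the M\"obius group, see \cite{AHS1}. The quantum area is $\cA=\lim\ve^{\gamma^2/2}e^{\gamma\phi_\ve}d^2z$, and the quantum boundary length is $\lim\ve^{\gamma^2/4}e^{\gamma\phi_\ve/2}|dz|$. Here $\phi_\ve$ denotes the circle or semicircle average.

\subsection{Quantum discs}
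Let $\QD=\int_0^\infty\QD(\ell)\,d\ell$ be the measure on unmarked quantum discs, disintegrated by boundary length. The \emph{uniform embedding} of a quantum surface is obtained from any embedding by applying a conformal automorphism sampled from Haar measure.

\begin{prop}\label{inputs}
The following statements hold.
\begin{enumerate}
\item[(a)] \textup{(\cite{AHS1,AHS2})} The uniform embedding of $\QD$ in $\D$ is $C\,\LF_\D$. The total mass of $\QD(\ell)$ is $C\ell^{-1-p}$.
\item[(b)] \textup{(\cite{AHS2})} Let $\kappa<4$. Sample two discs from $\int_0^\infty\ell\,\QD(\ell)\times\QD(\ell)\,d\ell$ and weld them by boundary length with a uniform twist. The uniform embedding of the resulting sphere with a loop is $C\,\LF_\C\times\mu$.
\item[(c)] \textup{(\cite{AG,ARS})} Under the normalized measure $\QD(\ell)$, the quantum area has the law of $\ell^2/(4\sin(\pi\beta)\,G)$, where $G$ is a standard gamma variable of shape $1/\beta$.
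\item[(d)] \textup{(\cite{Remy})} The boundary length $Y$ of $h_\D$ satisfies
$$
\E\,Y^s=(2\pi)^s\,\frac{\Gamma(1-s\beta)}{\Gamma(1-\beta)^s},\qquad s<1/\beta .
$$
\end{enumerate}
\end{prop}

For $\kappa>4$ each side of the loop is a tree of quantum discs, called a generalized quantum disc. Write $\GQD=\int_0^\infty\GQD(t)\,dt$ for their measure, disintegrated by generalized boundary length.

\begin{prop}[\cite{ACSW,AHSY}]\label{inputs2}
Let $\kappa\in(4,8)$.
\begin{enumerate}
\item[(a)] The image of $\mu_\kappa$ under taking the outer boundary is $C\mu_{16/\kappa}$.
\item[(b)] Proposition~\ref{inputs}(b) holds with $\GQD$ in place of $\QD$.
\item[(c)] The total mass of $\GQD(t)$ is $Ct^{-2-\beta}$. Under the normalized measure, the quantum area divided by $t^{2\beta}$ has a law that does not depend on $t$.
\item[(d)] Mark one disc in a sample of $\GQD$, using counting measure. Up to a constant factor, the result is obtained as follows. Sample the marked disc from $\QD$, and let $\ell$ be its boundary length. Let $(t_i)$ be the jumps of an independent $\beta$-stable subordinator on $[0,\ell]$. Attach to the boundary independent samples of the normalized measures $\GQD(t_i)$. The total generalized length is $\sum t_i$.
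\end{enumerate}
\end{prop}

\section{Screening}\label{SecScr}

In this section we prove that $\nu$ is finite, and we establish \eqref{B2} and the first formula in \eqref{B1}.

\subsection{Moving the background charge}
In the definition of $\LF_\C$, the background charge sits on the unit circle. It can be moved to any analytic Jordan curve, at a cost that depends only on the capacity of the curve.

\begin{lem}\label{neutral}
Let $\omega$ be the equilibrium measure of an analytic Jordan curve of capacity $e^T$. Then $\LF_\C$ is the law of $h^\omega-2QV^\omega+x$, where $x$ is sampled from $e^{2Q^2T}e^{-2Qx}dx$.
\end{lem}

\begin{proof}
If $x$ is sampled from Lebesgue measure, the law of $h=h^\omega+x$ does not depend on $\omega$. The measure $\LF_\C$ is the law of $h-2QV^{\omega_0}$ under the weight
$$
e^{-2Q(h,\omega_0)}=e^{-2Q(h,\omega)}\,e^{2Q(h,\omega-\omega_0)}.
$$
Put $J=(V^{\omega_0},\omega)$. Since $(V^\omega,\omega)=T$ and $(V^{\omega_0},\omega_0)=0$, the variable $(h,\omega-\omega_0)$ has variance $2J-T$. By the Cameron--Martin theorem, the second factor shifts $h$ by $2Q(V^{\omega_0}-V^\omega)$ and contributes $e^{2Q^2(2J-T)}$. This shift multiplies the first factor by $e^{-4Q^2(J-T)}$. The product of the two constants is $e^{2Q^2T}$.
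\end{proof}

For a loop with $\cp=1$ and $b=0$, let $f(z)=1/z+O(z)$ be the conformal map from $\D$ onto the component of $\widehat\C\setminus\eta$ containing $\infty$. For $(\phi,\eta)$ sampled from $\LF_\C\times\nu$, put
$$
\psi=\phi\circ f+Q\log|f'|,\qquad \xi=\text{the average of $\psi$ over }\{|z|=1/e\}.
$$
For a Borel set $S$, let
$$
I_k(S)=\int_{S^k}\prod_{i<j}|z_i-z_j|^{-\gamma^2}\prod_i d^2z_i,\qquad I_0(S)=1 .
$$

\begin{lem}\label{plane}
Let $S=U$ or $S=\widehat U$, and let $0\le k<1/\beta$ be an integer. Then
\begin{equation}\label{planeeq}
\int \mathbf 1_{\{0\le\xi\le1\}}\,e^{-k\gamma\xi}\,\cA(S)^k\,d(\LF_\C\times\nu)
=C\,e^{k^2\gamma^2/2-2k\gamma Q}\int I_k(S)\,d\nu,
\end{equation}
where $C$ depends on neither $k$ nor $S$.
\end{lem}

\begin{proof}
Fix $\eta$. The curve $f(\{|z|=1/e\})$ surrounds $\eta$ and has capacity $e$. Its equilibrium measure $\omega$ is the image of the uniform measure under $f$, and $V^\omega=1$ on and inside the curve.

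Apply Lemma~\ref{neutral} with $T=1$. The average of $\log|f'|$ over $\{|z|=1/e\}$ is $2$, because $z^2f'(z)$ has no zeros and equals $-1$ at the origin. Therefore $\xi=(\phi,\omega)+2Q=x$, and inside the curve $\phi=h^\omega+\xi-2Q$. By \eqref{cov}, the covariance of $h^\omega$ there is $1-\log|z-w|$. Wick's formula gives
$$
\E\big[\cA(S)^k\,\big|\,\xi,\eta\big]=e^{k\gamma(\xi-2Q)}\,e^{k^2\gamma^2/2}\,I_k(S).
$$
The measure of $\xi$ is $e^{2Q^2}e^{-2Q\xi}d\xi$ for every $\eta$, so integration gives \eqref{planeeq}.
\end{proof}

\subsection{The field in the exterior of the loop}
We now describe $\LF_\C\times\nu$ in terms of $\psi$. Let $\ell$ be the boundary length of $\psi$.

\begin{lem}\label{exterior}
If $\kappa<4$, then under $\LF_\C\times\nu$ the law of $\psi$ is $C\ell^{-p}\,\LF_\D$. Given $\psi$, the surface $(U,\phi)$ is a sample of the normalized measure $\QD(\ell)$.

If $\kappa>4$, the joint law of $\psi$ and the remaining surfaces is as follows. Sample $\psi$ from $C\,\LF_\D$ and attach trees as in Proposition~\ref{inputs2}(d). Weight by $t^{-1-\beta}$, where $t=\sum t_i$. The trees form $\widehat U\setminus U$, and given these data, $(U,\phi)$ is a sample of the normalized measure $\GQD(t)$.
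\end{lem}

\begin{proof}
Decorate a loop by a conformal map $f$ from $\D$ onto one of its complementary components. We sample $f(0)$ from the hyperbolic area of the components and the direction of $f'(0)$ uniformly, and call this measure $df$. On each component it is Haar measure on the set of uniformizing maps.

The M\"obius group acts freely on decorated loops, and each orbit has exactly one element with $f(z)=1/z+O(z)$. Hence an invariant measure is the product of Haar measure and a unique measure on these normalized elements. We call the latter the quotient measure. We compute the quotient of $\LF_\C(d\phi)\,\mu(d\eta)\,df$ in two ways.

\medskip\noindent\textbf{Step 1.} Let $\mu_*$ be the quotient of $\mu(d\eta)\,df$. It is rotation invariant, since $df$ is invariant under precomposition with rotations. In the coordinates
$$
g(z)=\frac{az+u}{1+\tau(az+u)},
$$
Haar measure on the M\"obius group is $d^2\tau\,d^2u\,d^2a/|a|^2$. If $f$ is the image under $g$ of a normalized map, then $\tau=1/f(0)$. When $\tau=0$, the loop has capacity $|a|$ and conformal center $u$. The density of hyperbolic area at $\infty$, in the coordinate $\tau$, is a constant times $\cp^2$.

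Both $\mu(d\eta)\,df$ and Haar measure are invariant under the maps $z\mapsto z/(1+\tau'z)$, which translate $\tau$. We may therefore compare their fibers over $\tau=0$. This shows that $\cp^2\mu$ is the image of $C\,s^{-1}ds\,d^2u\,\mu_*(d\eta)$ under $(s,u,\eta)\mapsto u+s\eta$. By \eqref{shape}, $\mu_*=C\nu$. Since $\LF_\C$ is M\"obius invariant, the quotient we seek is $C\,\LF_\C\times\nu$.

\medskip\noindent\textbf{Step 2.} By Propositions~\ref{inputs}(b) and \ref{inputs2}(b), $\LF_\C\times\mu$ is a constant times the uniform embedding of a welded surface. The measure $df$ is conformally invariant, so $f$ can be chosen before the Haar map is applied. By the invariance of Haar measure, we may start from the embedding in which $f$ is normalized. Thus the quotient is the welded surface with one disc marked and uniformly embedded in $\D$.

By Proposition~\ref{inputs}(a), and Proposition~\ref{inputs2}(d) if $\kappa>4$, the marked disc contributes $C\,\LF_\D$. If $\kappa<4$, the opposite side contributes $\ell\,\QD(\ell)$, of mass $C\ell^{-p}$. If $\kappa>4$, it contributes $t\,\GQD(t)$, of mass $Ct^{-1-\beta}$. Since the marked disc contains $\infty$, the opposite side is $U$.
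\end{proof}

\subsection{Simple loops}\label{simple}
Let $\kappa<4$ and $0\le k<1/\beta$. By Proposition~\ref{inputs}(c), the $k$-th moment of the area of a disc of boundary length $\ell$ is $M_k\ell^{2k}$, where
$$
M_k=\frac{\Gamma(1/\beta-k)}{(4\sin\pi\beta)^k\,\Gamma(1/\beta)} .
$$
By Lemma~\ref{exterior}, the left side of \eqref{planeeq} equals
\begin{equation}\label{disc}
C\,M_k\int\mathbf 1_{\{0\le\xi\le1\}}\,e^{-k\gamma\xi}\,\ell^{2k-p}\,d\LF_\D .
\end{equation}
Write $\psi=h_\D+x$. Then $\ell=e^{\gamma x/2}Y$ and $\xi=x+N$, where $N$ is the average of $h_\D$ over $\{|z|=1/e\}$. The variable $N$ is standard Gaussian. It is uncorrelated with the boundary values of $h_\D$, and hence independent of $Y$.

Since $p\gamma/2=Q$, the substitution $x=\xi-N$ turns the integral in \eqref{disc} into
$$
\E\,Y^{2k-p}\;\E\,e^{(2Q-k\gamma)N}\int_0^1e^{-2Q\xi}\,d\xi
=C\,e^{k^2\gamma^2/2-2k\gamma Q}\;\E\,Y^{2k-p}.
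$$
The exponential factor is the same as in \eqref{planeeq}. Hence
$$
\int I_k(U)\,d\nu=C\,M_k\,\E\,Y^{2k-p},
$$
with $C$ independent of $k$. The case $k=0$ shows that $\nu$ is finite. Dividing by this case and using Proposition~\ref{inputs}(d), we obtain
$$
\E_{\rm cap}I_k(U)=M_k\,\frac{(2\pi)^{2k}}{\Gamma(1-\beta)^{2k}}\,\frac{\Gamma(2+\beta-2k\beta)}{\Gamma(2+\beta)} .
$$
This is \eqref{B2}, because $\Gamma(\beta)\Gamma(1-\beta)=\pi/\sin\pi\beta$. For $k=1$ it reads $\E_{\rm cap}A=\pi/(1+\beta)=4\pi/(4+\kappa)$.

\subsection{Non-simple loops}\label{nonsimple}
Let $\kappa\in(4,8)$, so that $\beta=4/\kappa$. The quantities $\cp$, $b$ and $\widehat A$ depend only on the outer boundary; for $\widehat A$ this uses that the loop has zero area. Proposition~\ref{inputs2}(a) and the previous subsection show that $\nu$ is finite and that
$$
\E_{\rm cap}\widehat A=\frac{\pi}{1+\beta}.
$$
It remains to prove that $\E_{\rm cap}A=\beta\,\E_{\rm cap}\widehat A$, for then $\E_{\rm cap}A=4\pi/(4+\kappa)$.

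Apply Lemma~\ref{plane} with $k=1$ to $U$ and to $\widehat U$, and evaluate the left sides by Lemma~\ref{exterior} and Proposition~\ref{inputs2}(c). For fixed $\psi$, the sets $U$ and $\widehat U\setminus U$ contribute the same multiple of
$$
w_1=\E\,t^{\beta-1}\qquad\text{and}\qquad w_2=\E\Big[t^{-1-\beta}\sum t_i^{2\beta}\Big],
$$
respectively. By scaling, $w_2/w_1$ does not depend on $\ell$. So we may assume that $\E e^{-\lambda t}=e^{-\lambda^\beta}$. The jumps then have intensity $\beta s^{-1-\beta}ds/\Gamma(1-\beta)$, and the Mecke formula gives
$$
\E\Big[e^{-\lambda t}\sum t_i^{2\beta}\Big]=\frac{\Gamma(1+\beta)}{\Gamma(1-\beta)}\,\lambda^{-\beta}e^{-\lambda^\beta}.
$$
Using $t^{-a}=\Gamma(a)^{-1}\int_0^\infty\lambda^{a-1}e^{-\lambda t}d\lambda$, we find
\begin{align*}
\Gamma(1-\beta)\,w_1&=\int_0^\infty\lambda^{-\beta}e^{-\lambda^\beta}d\lambda=\frac{\Gamma(1/\beta-1)}{\beta},\\
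\Gamma(1-\beta)\,w_2&=\int_0^\infty e^{-\lambda^\beta}d\lambda=\frac{\Gamma(1/\beta)}{\beta}.
\end{align*}
Thus $w_2/w_1=1/\beta-1$ and $w_1/(w_1+w_2)=\beta$, as required.

\section{Ward's identities}\label{SecWard}

In this section we relate the radius of gyration to the capacity and prove the main theorems.

\subsection{Lie derivatives}
The maps $\varphi_t(z)=z/(1-tz)$, $t\in\C$, form the flow of the vector field $z^2\pa_z$. For a functional $F$ of the loop, put
$$
\LL^+F(\eta)=\pa_t\big|_{t=0}F(\varphi_t(\eta)),\qquad \LL^-F(\eta)=\pa_{\bar t}\big|_{t=0}F(\varphi_t(\eta)).
$$
Since $\varphi_t\circ\varphi_s=\varphi_{t+s}$, iterated Lie derivatives are higher derivatives in $t$.

\begin{lem}\label{Lie}
We have
$$
\LL^+\bar c=d\,R^2,\qquad \LL^+\bar b=\cp^2,\qquad \LL^+\log\cp=b,\qquad \LL^+b=b^2-3\sigma,
$$
where $\sigma$ is a translation invariant functional with $|\sigma|\le\cp^2$.
\end{lem}

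\begin{proof}
The length of $\varphi_t(\eta)$ is $\int|1-tz|^{-2d}dm(z)$. Differentiating its logarithm gives $\LL^-\log L=d\,\bar c$ and $\LL^+\LL^-\log L=d^2R^2$. This proves the first formula.

Let $g$ be the inverse of the exterior conformal map, and write
$$
\cp\cdot g(z)=z-b+\sigma/z+O(z^{-2}).
$$
The coefficient $\sigma$ is translation invariant, and $|\sigma|\le\cp^2$ by the area theorem. Put
$$
H(t)=1/g(1/t)=\cp\cdot\big(t+bt^2+(b^2-\sigma)t^3+\cdots\big).
$$
The map $\varphi_t$ sends $1/t$ to $\infty$, and $1/\varphi_t(z)=1/z-t$. Hence $\varphi_t(\eta)$ has capacity $|H'(t)|/(1-|H(t)|^2)$, whose logarithm is
$$
\log\cp+\operatorname{Re}\big(2bt+(b^2-3\sigma)t^2\big)+\cp^2|t|^2+O(|t|^3).
$$
The other three formulas follow.
\end{proof}

\subsection{Ward's identity for loops}

\begin{prop}\label{Ward}
If $\nu$ is finite, then $d\,\langle R^2\rangle=\langle\cp^2\rangle$.
\end{prop}

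\begin{proof}
Choose a radial function $\chi\in C_c^\infty(\C)$ with $\int\chi=1$, and $\theta\in C_c^\infty(0,\infty)$ with $\int\theta(s)\,ds/s=1$. Put
$$
F=\chi(b)\,\theta(\cp),\qquad G=\bar c-\bar b .
$$
A loop lies within distance $2\cp$ of $b$. So for small $|t|$, the loops with $F(\varphi_t(\eta))\ne0$ lie in a fixed disc and have capacity bounded below. By \eqref{shape} they form a set of finite measure. On this set the first derivatives in $t$ of $(FG)(\varphi_t(\eta))$ are uniformly bounded. We may therefore differentiate the invariance of $\mu$ under $\varphi_t$, which gives
\begin{equation}\label{IBP}
\int F\,\LL^+G\,d\mu=-\int G\,\LL^+F\,d\mu .
\end{equation}

By Lemma~\ref{Lie}, $\LL^+G=dR^2-\cp^2$. This functional is quadratic, so the left side of \eqref{IBP} equals $d\langle R^2\rangle-\langle\cp^2\rangle$. On the other hand,
$$
\LL^+F=\big((b^2-3\sigma)\,\pa\chi(b)+\cp^2\,\bp\chi(b)\big)\,\theta(\cp)+b\,\chi(b)\cp\,\theta'(\cp).
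$$
Integrate over translations of the loop. This changes $b$ and leaves $G$, $\sigma$ and $\cp$ fixed. We have $\int\pa\chi=\int\bp\chi=0$, and $\int b^2\pa\chi=-2\int b\chi=0$ because $\chi$ is radial. Hence the right side of \eqref{IBP} vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmB}]
Subsections~\ref{simple} and \ref{nonsimple} prove everything except the second formula in \eqref{B1}. That formula is Proposition~\ref{Ward}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmA}]
By \eqref{bracket} and Theorem~\ref{ThmB}, $A$ and $R^2$ are $\nu_1$-integrable, and their integrals have the stated ratio. It remains to show that $\langle L^{2/d}\rangle<\infty$.

Let $W=\iint|z-w|^{2-2d}\,dm(z)\,dm(w)$, which is a quadratic functional. Integrate $\chi(z)\,\theta(|z-w|)\,|z-w|^{2-2d}$ against \eqref{twopt}, with $\chi,\theta\ge0$ as above. By \eqref{shape} this gives $\langle W\rangle=2\pi C<\infty$. The weighted arithmetic-geometric mean inequality, with weights $1-1/d$ and $1/d$, gives
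$$
L^{2/d-2}\le L^{-2}|z-w|^2+|z-w|^{2-2d}.
$$
Integrating against $m\otimes m$, we get $L^{2/d}\le2R^2+W$. This completes the proof.
\end{proof}

\begin{rmk*}
For $\kappa=8/3$ there is a second derivation that avoids Liouville fields. The proof of Proposition~\ref{Ward} applies to the Brownian loop measure, with $m$ the occupation measure and $d=2$. A Brownian loop of unit duration has $\E R^2=1/6$, and $\E\widehat A=\pi/5$ by \cite{GT}. Hence $\langle\widehat A\rangle/\langle\cp^2\rangle=3\pi/5$. By \cite{W,Z}, the outer boundary of the Brownian loop has law $C\mu_{8/3}$. This agrees with \eqref{B1}.
\end{rmk*}

\subsection{The derivative in the modulus}

\begin{proof}[Proof of Theorem~\ref{ThmC}]
By \cite{ACSW}, the loop intensity of the nested whole-plane $\CLE(\kappa)$ is a constant multiple of $\mu$; see also \cite{KW}. We normalize $\mu$ to be this intensity.

The logarithms of the conformal radii of the loops surrounding $0$ form a stationary renewal process \cite{KW,MWW}. By \cite{SSW}, its mean spacing is $\pi\tan(4\pi/\kappa)/(1-\kappa/4)$. Substituting $z=su$ in \eqref{shape} shows that its intensity is $\langle A\rangle$. Thus
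\begin{equation}\label{density}
\langle A\rangle=\frac{1-\kappa/4}{\pi}\cot\frac{4\pi}{\kappa}.
\end{equation}

The length on the cylinder is invariant under dilations. The same substitution, now with $\nu_1$, gives
$$
\E N_\ve(r)=r\int a_\ve(\eta)\,\nu_1(d\eta),
$$
where $a_\ve(\eta)$ is the area of $\{u:P(u)>\ve^d\}$ and $P(u)=\int|u-z|^{-d}dm(z)$.

Let $D$ be the diameter of $\eta$. Since $L=1$ and $c=0$, the set $\{P>\ve^d\}$ contains $\{|u|<1/\ve-D\}$ and is contained in $\{|u|\le1/\ve+D\}$. For $|u|>2D$, the function $P$ decreases along rays, and
$$
P(u)=|u|^{-d}\Big(1+\frac{d^2R^2}{4|u|^2}+\frac{d(d+2)}{4}\operatorname{Re}\frac{\int z^2dm}{u^2}+O\Big(\frac{D^3}{|u|^3}\Big)\Big).
$$
Suppose that $\ve D$ is less than a small constant. Solve $P=\ve^d$ on each ray and integrate over the angle. The term with $u^{-2}$ has mean zero, so
$$
a_\ve=\frac{\pi}{\ve^2}+\frac{\pi d}{2}R^2+O(\ve D^3).
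$$
For the other values of $\ve D$, both $a_\ve$ and $\pi/\ve^2$ are $O(D^2)$. Hence $|a_\ve-\pi/\ve^2|\le CD^2\le 16C\cp^2$ in all cases. By dominated convergence,
$$
\pa_r\E N_\ve(r)=\frac{\pi\langle L^{2/d}\rangle}{\ve^2}+\frac{\pi d}{2}\langle R^2\rangle+o(1).
$$
By Theorem~\ref{ThmA} and \eqref{density}, the constant term equals
$$
\frac12\Big(1+\frac\kappa4\Big)\langle A\rangle=\frac{16-\kappa^2}{32\pi}\cot\frac{4\pi}\kappa .
$$
Finally, $d\mathbf c/d\kappa=3(16-\kappa^2)/(2\kappa^2)$ and $d\log n/d\kappa=4\pi\kappa^{-2}\tan(4\pi/\kappa)$. Their ratio is twelve times this constant.
\end{proof}

\subsection{Ward's identity for open curves}
Here we use the vector field that vanishes at both endpoints. Let $\eta_0$ be a whole-plane $\SLE(\kappa)$ from $0$ to $\infty$. Its law is invariant under multiplication by $e^\zeta$, $\zeta\in\C$. Its Minkowski content measure $m_0$ exists by \cite{LR} and local absolute continuity. By \cite{MZ} and scaling, $m_0$ has intensity $C|z|^{d-2}d^2z$.

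\begin{proof}[Proof of Theorem~\ref{ThmD}]
The map
$$
M_\zeta(z)=\frac{z+e^\zeta}{2(z-e^\zeta)}
$$
sends $\eta_0$ to a whole-plane $\SLE(\kappa)$ from $-1/2$ to $1/2$. Let $L(\zeta)$, $c(\zeta)$ and $R(\zeta)$ refer to this image. They are stationary random fields, smooth off the null set $\Lambda=\{\zeta:e^\zeta\in\eta_0\}$. We have
$$
L(\zeta)=\int\Big|\frac{e^\zeta}{(z-e^\zeta)^2}\Big|^d\,dm_0(z).
$$
The logarithmic derivative of the integrand in $\zeta$ is $d\,M_\zeta(z)$. Therefore $\pa\log L=d\,c$ and $\pa\bp\log L=d^2R^2$. With $q=2y/d$, this gives
\begin{equation}\label{Lap}
\pa L^{-q}=-qd\,c\,L^{-q},\qquad \bp\pa L^{-q}=qd^2\big(q|c|^2-R^2\big)L^{-q}.
\end{equation}

Put $\delta(\zeta)=\min(1,\operatorname{dist}(\zeta,\Lambda))$. The curve $M_\zeta(\eta_0)$ lies in the disc of radius $C/\delta$ about the origin, so $|c|+R\le C/\delta$. Since $q>2/d$, Lemma~\ref{moment} gives $\E\,\delta^{-2}L^{-q}<\infty$. In particular, all the expectations in the theorem and in the definition of $\E_y$ are finite.

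Let $\chi_\ve$ be the indicator of $\{\delta>2\ve\}$, mollified at scale $\ve$. The field $\chi_\ve\,\pa L^{-q}$ is smooth and stationary, and both it and its $\bp$-derivative are integrable. Integrating against a test function shows that
$$
\E\,\bp\big(\chi_\ve\,\pa L^{-q}\big)=0 .
$$
We have $|\bp\chi_\ve|\le C\delta^{-1}\mathbf 1_{\{\delta\le3\ve\}}$. Letting $\ve\to0$ and using \eqref{Lap} and dominated convergence, we obtain
$$
\E\big[L^{-q}R^2\big]=q\,\E\big[L^{-q}|c|^2\big].
$$
For the endpoints $\pm1/2$ we have $|c|^2=R_m^2-R^2-R_e^2/4$. For quadratic $X$, the expectation $\E_yX$ is a fixed multiple of $\E[L^{-q}X]$. Since $2/q=d/y$, the theorem follows.
\end{proof}

\appendix

\section{Negative moments of the length}\label{App}

We use two known facts about radial $\SLE(\kappa)$ in $\D$ started from $1$.
\begin{itemize}
\item If it is aimed at $0$, then it comes within distance $s$ of a point $z\in\pa\D$ with probability at most $C(s/|z-1|)^{8/\kappa-1}$, see \cite{MZ}.
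\item If it is aimed at $w$ and parametrized by capacity from $0$, then it is a radial $\SLE(\kappa;\kappa-6)$ with force point $w$, see \cite{SW}. In particular, its drift is bounded as long as the image of $w$ stays a fixed distance away from the image of the tip.
\end{itemize}

\begin{lem}\label{moment}
Let $\delta=\min(1,\operatorname{dist}(1,\eta_0))$ and $L=\int|z-1|^{-2d}dm_0(z)$. Then $\E\,\delta^{-2}L^{-q}<\infty$ for all $q>2/d$.
\end{lem}

\begin{proof}
Put $K=100$. For $j\le0$, let $T_j$ be the first time that $|\eta_0|=K^{j-1}$. For $j\ge1$, let $T_j$ be the first time that $|\eta_0-1|=K^{-j}$. Let $L_j$ be the contribution of $\eta_0[T_j,T_{j+1}]$ to $L$. We claim that for each $\alpha>0$ there is $\lambda>0$ such that, for $j\ne0$ and on $\{T_j<\infty\}$,
\begin{equation}\label{step}
\P\big[T_{j+1}<\infty,\ L_j<\lambda K^{jd}\,\big|\,\FF_{T_j}\big]\le\alpha .
\end{equation}

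For a radial Loewner curve in $\D$, let $E_s$ be the event that its content in $\{s\le|z|\le1-s\}$ up to capacity time $1$ is less than $s$. For radial $\SLE(\kappa)$ aimed at $0$, we have $\P(E_s)\to0$ as $s\to0$, because the content is almost surely positive.

Suppose that $j<0$. Map the unbounded component at time $T_j$ onto $\D$, sending $\infty$ to $0$ and the tip to $1$. The rest of the curve becomes a radial $\SLE(\kappa)$. By Koebe's theorem, it runs for capacity time at least $\log25>2$ before $T_{j+1}$. Off $E_s$, the distortion theorem gives $L_j\ge\lambda(s)K^{jd}$. This proves \eqref{step} for $j<0$.

Suppose that $j\ge1$. If $1$ is separated from $\infty$ before $T_{j+1}$, then $T_{j+1}=\infty$, so we may disregard this event. Map the unbounded component at time $T_j$ onto $\D$, sending $1$ to $0$ and the tip to $1$. As before, reaching $T_{j+1}$ takes capacity time at least $2$, and off $E_s$ we have $L_j\ge\lambda(s)K^{jd}$. Let $\tau$ be the first capacity time at which the image of the target is within distance $\epsilon$ of the image of the tip.

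If $\tau\le1$, then after uniformizing again at time $\tau$, the curve must still hit $\{|z|\le1/e\}$ in order to reach $T_{j+1}$. Let $w$ be the target in these coordinates, so that $|w-1|\le\epsilon$. Apply the automorphism of $\D$ that sends $w$ to $0$ and fixes $1$. The image of $\{|z|\le1/e\}$ lies within distance $C(1-|w|)$ of a boundary point, and for small $\epsilon$ this point is at distance at least $(1-|w|)/(C\epsilon)$ from $1$. By the first fact above, the hitting probability is at most $\alpha/2$ if $\epsilon$ is small enough. We fix such an $\epsilon$.

Up to time $\min(\tau,1)$, the drift of the driving function is bounded in terms of $\epsilon$. By Girsanov's theorem and the Cauchy--Schwarz inequality, $E_s\cap\{\tau>1\}$ has probability at most $C(\epsilon)\P(E_s)^{1/2}$. This is at most $\alpha/2$ for small $s$, which proves \eqref{step}.

Now fix $k\ge0$ and $i\ge1$. If $T_k<\infty$ and $L<\lambda K^{(k-i)d}$, then the event in \eqref{step} occurs for every $j\ne0$ with $k-i\le j<k$. This has probability at most $\alpha^{i-1}$. Choosing $\alpha<K^{-dq}$ and summing over $i$, we get
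$$
\E\big[L^{-q};\,T_k<\infty\big]\le CK^{-kdq}.
$$
On $\{T_k<\infty=T_{k+1}\}$ we have $\delta\ge K^{-k-1}$. Hence
$$
\E\,\delta^{-2}L^{-q}\le C\sum_{k\ge0}K^{k(2-dq)}<\infty. \qedhere
$$
\end{proof}

\end{document}
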